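\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\p{\partial}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cR{\mathcal R}
\def\e{\epsilon}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\KE{K\"ahler-Einstein }
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Completeness of K\"ahler-Ricci flow on Stein manifolds]
{On existence and completeness of K\"ahler-Ricci flow on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega_0$ be an exact \K form on a Stein manifold. We prove that if the \KR flow from $\omega_0$ has a smooth solution on $[0,T)$, then it has a solution on $[0,T)$ which is complete at every positive time. The optimal $T$ is characterized by an inequality for volume forms. The metric $\omega_0$ need not be complete, and nothing is assumed about its curvature or the volume of its balls. In particular, a complete solution exists whenever the Ricci curvature of $\omega_0$ is bounded above. We also prove that a Stein manifold has a complete \KE metric of negative Ricci curvature if and only if it has a \K metric, complete or not, whose Ricci curvature is bounded above by a negative constant. The proofs combine Bamler's theory of Ricci flow with the peak section method of Donaldson and Sun.
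\end{abstract}

\maketitle

\section{introduction}

A basic problem on a noncompact \K manifold $(M^n,\omega_0)$ is to decide when the \KR flow
\begin{equation}\label{e-KR}
\p_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0
\end{equation}
has a complete solution. Shi \cite{Shi} found one when $\omega_0$ is complete with bounded curvature. Much of the later work was motivated by Yau's uniformization conjecture, in which the curvature may be unbounded. See \cite{Liu,LT2} for the case of maximal volume growth and \cite{OA} for an announced proof in general.

The usual construction, as in He \cite{He} and Lee-Tam \cite{LT1}, is to flow complete metrics of bounded curvature on large domains and let the domains exhaust $M$. The limit is complete because of a uniform estimate $|\Rm|\le a/t$, and this estimate requires hypotheses on the initial geometry. For $n=1$ no hypotheses are needed: Giesen and Topping \cite{GT} proved that every metric on a surface starts a flow which is complete for $t>0$. For $n\ge2$, complete solutions have been constructed in the following situations, among others:
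\begin{enumerate}
\item[(i)] $\omega_0$ is complete and noncollapsed, and satisfies suitable lower curvature bounds \cite{He,LT1,LT2}.
\item[(ii)] $\omega_0$ is controlled by a complete background metric with curvature bounds \cite{CL,CLT,GLS,HLT}. In \cite{GLS,HLT}, $\omega_0$ may be incomplete.
\item[(iii)] $M$ is Stein and carries a complete \K metric whose holomorphic sectional curvature is bounded above by a negative constant \cite{Lee}.
\end{enumerate}

We show that on a Stein manifold, completeness requires no geometric hypothesis. All manifolds are connected, and $\Ric(\mu)=-\ddb\log\mu$ for a smooth positive volume form $\mu$.

\begin{thm}\label{t-intro-1}
Let $M^n$ be a Stein manifold, let $\omega_0$ be a smooth exact \K form on $M$, not necessarily complete, and let $0<T\le\infty$. The following are equivalent:
\begin{enumerate}
\item[(a)] \eqref{e-KR} has a smooth solution on $M\times[0,T)$;
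\item[(b)] for every $0<s<T$ there is a volume form $\mu$ on $M$ with
$$\omega_0-s\Ric(\mu)>0,\qquad (\omega_0-s\Ric(\mu))^n\ge\mu;$$
\item[(c)] \eqref{e-KR} has a smooth solution on $M\times[0,T)$ such that $\omega(t)$ is complete for all $0<t<T$.
\end{enumerate}
\end{thm}

Every \K form is exact if $H^2(M,\R)=0$, for example on $\C^n$ or on an open Riemann surface. Condition (b) plays the role of the cohomological criterion of Tian-Zhang \cite{TZ} on compact manifolds, and of the criterion of Lott-Zhang \cite{LZ} for solutions with bounded curvature. It is often easy to check.

\begin{cor}\label{c-intro}
Let $M$ and $\omega_0$ be as in Theorem \ref{t-intro-1}. Suppose $\omega_0\ge\eta$ for a \K metric $\eta$, not necessarily complete, with $\Ric(\eta)\le\Lambda\eta$ and $\Lambda\ge0$. Then \eqref{e-KR} has a solution on $M\times[0,1/\Lambda)$ which is complete for $t>0$. Here $1/0=\infty$.
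\end{cor}

Taking $\eta=\omega_0$, we see that an upper bound on the Ricci curvature suffices. For instance, every \K Cartan-Hadamard manifold starts a complete flow which exists for all time. The corollary also covers every \K metric on $\C^n$ which dominates a positive multiple of the Fubini-Study metric.

The same completeness problem arises for \KE metrics, which correspond to solutions with $\omega_0=0$. Cheng and Yau \cite{CY} constructed complete \KE metrics on strictly pseudoconvex domains and took limits along exhaustions. Mok and Yau \cite{MY} proved that the limit is complete on a bounded pseudoconvex domain, using the distance to the boundary as a barrier. An abstract Stein manifold has no such barrier, and to our knowledge the general case was open.

\begin{thm}\label{t-intro-2}
For a Stein manifold $M^n$ the following are equivalent:
\begin{enumerate}
\item[(a)] there is a \K metric $\eta$, not necessarily complete, with $\Ric(\eta)\le-c\eta$ for some $c>0$;
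\item[(b)] there is a volume form $\mu$ with $-\Ric(\mu)>0$ and $(-\Ric(\mu))^n\ge\mu$;
\item[(c)] there is a complete \K metric $\omega_{KE}$ with $\Ric(\omega_{KE})=-\omega_{KE}$.
\end{enumerate}
In this case every exact \K form starts a solution of \eqref{e-KR} on $M\times[0,\infty)$ which is complete for $t>0$ and satisfies $\omega(t)/t\to\omega_{KE}$ in $C^\infty_{loc}$ as $t\to\infty$.
\end{thm}

\begin{rem}
Theorem \ref{t-intro-1} does not assert that (b) holds for some $T>0$ for every $\omega_0$, and we do not treat forms which are not exact. We do not discuss uniqueness either; see \cite{HP} for recent work on it.
\end{rem}

We also use an exhaustion, but we prove completeness without a uniform curvature bound. Suppose the limit has a divergent curve $\gamma$ of finite length. The approximating flows are complete, so each of them keeps apart two points far out on $\gamma$. We separate these points by a pluricanonical section and pass to a limit section on $M$. The norm of this section is Lipschitz along $\gamma$, yet it oscillates near the end of $\gamma$, which is impossible.

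The construction of peak sections, including the use of tensor powers to remove holonomy, is due to Donaldson and Sun \cite{DS}. It was applied to limits of \KR flows by Hallgren-Jian-Song-Tian \cite{HJST}. We rely on Bamler's heat kernel estimates and structure theory \cite{Ba1,Ba2,Ba3}. Our weight for sections is the Ricci potential used by Song-Tian \cite{ST}. An important point is a gradient estimate for sections, Lemma \ref{l-section}, which needs no upper bound on the scalar curvature.

In section 2 we reduce the results above to Theorem \ref{t-limit}. Its convergence statement is proved in section 3, and its completeness statement in section 4.

\section{existence of K\"ahler-Ricci flow}

Fix a volume form $\Omega$ on the Stein manifold $M$. A {\it potential} of a solution $\omega(t)$ is a smooth function $\Phi$ with
\begin{equation}\label{e-pot}
\omega(t)=-t\Ric(\Omega)+\ddb\Phi,\qquad \p_t\Phi=\log\frac{\omega^n}{\Omega}.
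\end{equation}
An exact \K form on $M$ can be written as $\omega_0=\ddb\varphi_0$. Any solution of \eqref{e-KR} then has the potential $\varphi_0+\int_0^t\log(\omega^n/\Omega)\,dt$.

Fix a point $p$, a smooth strictly plurisubharmonic exhaustion $\rho\ge0$, and regular values $c_j>\rho(p)$ increasing to infinity. Let $U_j$ be the component of $\{\rho<c_j\}$ containing $p$. We call a solution {\it regular} if it is complete and, on compact time intervals, the curvature and its covariant derivatives are bounded and the injectivity radius is bounded below.

\begin{thm}\label{t-limit}
Let $\omega_j(t)$ be regular solutions on $U_j\times(0,T)$ with potentials $\Phi_j$. Suppose:
\begin{enumerate}
\item[(i)] on each compact subset of $M\times(0,T)$, the $\Phi_j$ are uniformly bounded above for large $j$;
\item[(ii)] for each $T'<T$ there are smooth functions $\psi_j$ on $M\times(0,T']$ with $\psi_j\le\Phi_j$ on $U_j$ and $-t\Ric(\Omega)+\ddb\psi_j>0$ on $M$. On compact sets, the $\psi_j$ are uniformly bounded and these forms are uniformly positive.
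\end{enumerate}
Then a subsequence of $\Phi_j$ converges in $C^\infty_{loc}(M\times(0,T))$ to a potential $\Phi$ of a solution $\omega(t)$. If $\Phi_j\ge\Phi$ on $U_j\times(0,T)$ along this subsequence, then $\omega(t)$ is complete for every $t\in(0,T)$.
\end{thm}

We assume this theorem for the rest of the section. A subsolution or supersolution of \eqref{e-pot} is defined by replacing the second equality by $\le$ or $\ge$, with $\omega(t)>0$ given by the first. By the maximum principle, a subsolution lies below a supersolution on $U_j\times[0,T']$ if it does so at $t=0$ and, in the limiting sense, at $\p U_j$.

\begin{proof}[Proof of Theorem \ref{t-intro-1}]
Clearly (c) implies (a).

(a)$\Rightarrow$(b). Let $\omega(t)$ be a solution, with potential $\Phi$ and $\Phi(0)=\varphi_0$. Take $s<s'<T$ and a positive continuous probability density $\lambda$ on $[0,s']$ with mean $s$. Then $\hat\lambda(t)=s^{-1}\int_t^{s'}\lambda$ is a probability density, and $\hat\lambda\le C\lambda$. Put
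$$\psi=\frac1s\int_0^{s'}(\Phi-\varphi_0)\lambda\,dt=\int_0^{s'}(\p_t\Phi)\hat\lambda\,dt .$$
Then
$$\omega_0-s\Ric(e^\psi\Omega)=\int\omega(t)\lambda\,dt\ge C^{-1}\int\omega(t)\hat\lambda\,dt.$$
By concavity of $\log\det$, the volume form of the right side is at least $C^{-n}e^\psi\Omega$. So (b) holds with $\mu=C^{-n}e^\psi\Omega$.

(b)$\Rightarrow$(c). Let $b_j=\log c_j-\log(c_j-\rho)\ge0$ on $U_j$. Choose $\e_j>0$ so that $\e_jb_j\to0$ in $C^\infty_{loc}(M)$. The metric $\hat\omega_j=\omega_0+\e_j\ddb b_j$ is complete with bounded geometry \cite{CY}. Moreover, $\hat\omega_j^n=(c_j-\rho)^{-n-1}\Omega_j$, where $\Omega_j$ is smooth and positive on $\overline U_j$. Hence for each $s>0$ and large $A$,
$$\hat\omega_j-s\Ric(\hat\omega_j)+A\ddb\rho=\hat\omega_j+s(n+1)\ddb b_j-s\Ric(\Omega_j)+A\ddb\rho$$
is uniformly equivalent to $\hat\omega_j$. The function $A\rho$ and its covariant derivatives are bounded. This is the criterion of \cite[Theorem 4.1]{LZ} for the flow to exist with bounded curvature on $[0,s)$. So $\hat\omega_j$ starts a regular solution $\omega_j(t)$ on $U_j\times[0,\infty)$.

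Let $\Phi_j$ be its potential with $\Phi_j(0)=\varphi_0+\e_jb_j$. On bounded time intervals $\p_t\Phi_j$ is bounded below, so $\Phi_j\to\infty$ uniformly at $\p U_j$. By comparison, $\Phi_k\le\Phi_j+1$ on $U_j$ for large $k$. This gives condition (i) of Theorem \ref{t-limit}.

Let $\mu=e^\psi\Omega$ satisfy (b) with $s=T'$, and put $\eta=\omega_0-T'\Ric(\mu)$. The function
$$\Psi=\varphi_0+t\psi+n\left(t\log(t/T')-t\right)$$
satisfies $-t\Ric(\Omega)+\ddb\Psi=(1-t/T')\omega_0+(t/T')\eta\ge(t/T')\eta$ for $t\le T'$. So $\Psi$ is a subsolution, and $\Psi\le\Phi_j$. This gives (ii).

Thus a subsequence of $\Phi_j$ converges smoothly for $0<t<T$ to some $\Phi$. Since $\hat\omega_j\to\omega_0$ in $C^\infty_{loc}$, pseudolocality (\cite{CTY}, see also \cite[Theorem 4.3]{LT1}) bounds the curvature of $\omega_j(t)$ on any compact set for a short time, uniformly in $j$. The local derivative estimates up to the initial time \cite[Theorem 3.29]{MT} then show that the convergence is smooth on $M\times[0,T)$. So $\Phi(0)=\varphi_0$, and comparison gives $\Phi\le\Phi_j$. By Theorem \ref{t-limit}, $\omega(t)$ is complete for $t>0$.
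\end{proof}

\begin{proof}[Proof of Corollary \ref{c-intro}]
For $s<1/\Lambda$, take $\mu=(1-s\Lambda)^n\eta^n$ in (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-intro-2}]
Clearly (c) implies (a), and (a) implies (b) with $\mu=c^n\eta^n$. Assume (b), with $\mu=e^\psi\Omega$. By \cite{CY}, $U_j$ has a complete metric $\chi_j$ of bounded geometry with $\Ric(\chi_j)=-\chi_j$, and $f_j=\log(\chi_j^n/\Omega)\to\infty$ at $\p U_j$. The maximum principle gives $\psi\le f_{j+1}\le f_j$ on $U_j$.

Write $\ell(t)=n(t\log t-t)$. The regular solutions $t\chi_j$ have potentials $tf_j+\ell$, which decrease in $j$ and are bounded below by $t\psi+\ell$. By Theorem \ref{t-limit}, $f_j$ converges smoothly to a function $f$, and $\omega_{KE}=-\Ric(\Omega)+\ddb f$ is complete. Since $\omega_{KE}^n=e^f\Omega$, this proves (c).

Now let $\omega_0=\ddb\varphi_0>0$. Condition (b) of Theorem \ref{t-intro-1} holds for all $s$, with $\mu=s^n\omega_{KE}^n$. Let $\Phi_j$ and $\Phi$ be as in the proof of that theorem, and choose $A_j$ with $\omega_0\le A_j\chi_j$. On $U_j$, comparison gives
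$$\varphi_0+tf+\ell\le\Phi_j,\qquad \Phi\le\varphi_0+tf_j+n\int_0^t\log(r+A_j)\,dr .$$
Hence the potentials $\Phi^\lambda(t)=\lambda^{-1}\Phi(\lambda t)-nt\log\lambda$ of $\lambda^{-1}\omega(\lambda t)$ converge locally uniformly to $tf+\ell$ as $\lambda\to\infty$. Given $\lambda_k\to\infty$, choose $j(k)$ so large that $\Phi_{j(k)}^{\lambda_k}-\Phi^{\lambda_k}\to0$ in $C^\infty_{loc}$. The first part of Theorem \ref{t-limit}, with $\psi_k=\varphi_0/\lambda_k+tf+\ell$, shows that the convergence is smooth.
\end{proof}

\section{estimates of holomorphic sections}

In this section we prove the first part of Theorem \ref{t-limit}. The Riemannian metrics $g(t)=2\omega(t)(\cdot,J\cdot)$ solve $\p_tg=-2\Ric(g)$. Their Laplacian is $\Delta=\tr_\omega\ddb$, and their scalar curvature is $R=\tr_\omega\Ric(\omega)$. Write $\Box=\p_t-\Delta$. Since $\Box R=|\Ric|^2\ge R^2/n$, a regular solution on $(0,T)$ satisfies
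\begin{equation}\label{e-R}
R\ge-n/t .
\end{equation}

Let $K(x,t;\cdot,s)=(4\pi(t-s))^{-n}e^{-f}$ be the conjugate heat kernel, and let $d\nu_{x,t;s}=K\,dV_s$ be the associated probability measure. Put
$$u_s(x,t)=n-\int f\,d\nu_{x,t;s}.$$
This is the negative of the pointed Nash entropy. We need the following results from \cite[sections 2--5, 7, 8]{Ba1}. Bamler's theory applies to complete flows with bounded curvature on compact time intervals; see \cite[Appendix A]{Ba4}.

\begin{lma}\label{l-Bamler}
Consider a regular solution with $(t-s)R\ge-n$ on $[s,t]$. There is $C=C(n)$ such that:
\begin{enumerate}
\item[(i)] $u_s(x,t)$ is nonnegative and nonincreasing in $s$. Also $|\nabla u_s|^2\le C/(t-s)$ and $0\le\Box u_s\le C/(t-s)$.
\item[(ii)] $K(x,t;\cdot,s)\le C(t-s)^{-n}e^{u_s(x,t)}$. The ball $B_t(x,A\sqrt{t-s})$ has volume at most $C(n,A)(t-s)^ne^{-u_s(x,t)}$.
\item[(iii)] $\int R\,d\nu_{x,t;s}\le n/(t-s)$.
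\item[(iv)] $\nu_{x,t;s}$ has a center, that is, a point $z$ with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le C(t-s)$.
\item[(v)] The $1$-Wasserstein distance $D_r(x,y)$ between $\nu_{x,t;r}$ and $\nu_{y,t;r}$ with respect to $g(r)$ is nondecreasing in $r$, and is at most $d_t(x,y)$. For $r=(s+t)/2$,
$$|u_s(x,t)-u_s(y,t)|\le C\big(1+D_r(x,y)/\sqrt{t-s}\big).$$
\item[(vi)] If $\Box a=0$ and $0<a<1$ on $(s,t]$, then $\mathcal E^{-1}(a(\cdot,t))$ is $(t-s)^{-1/2}$-Lipschitz, where $\mathcal E(x)=(4\pi)^{-1/2}\int_{-\infty}^xe^{-y^2/4}dy$.
\end{enumerate}
\end{lma}

Let $\omega(t)$ be a regular solution on $U\times(0,T)$ with potential $\Phi$. Fix $t_0\in(0,T)$ and an integer $l\ge4$, and put
$$m=l/t_0,\qquad s=t_0-1/m .$$
Let $|\cdot|_\Omega$ be the metric induced by $\Omega$ on powers of the canonical bundle $K_U$. We give $K_U^l$ the time dependent metric
\begin{equation}\label{e-h}
h=|\cdot|^2_\Omega\exp\big(-m\Phi-m(t_0-t)\p_t\Phi-mn(t-t_0)\big).
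\end{equation}
By \eqref{e-pot}, its curvature $\Theta$ satisfies
\begin{equation}\label{e-Theta}
\Theta=m\big(\omega-(t_0-t)\Ric(\omega)\big),\qquad \p_t\log h=-\tr_\omega\Theta .
\end{equation}
For a holomorphic section $\sigma$, put $H=|\sigma|_h^2$ and $G=|\nabla\sigma|$. Then
\begin{equation}\label{e-norm}
H(\cdot,t_0)=|\sigma|^2_\Omega e^{-m\Phi(t_0)},\quad
\|\sigma\|^2:=m^n\!\int_UH\,dV_s=c_nm^n\!\int_U|\sigma|_\Omega^2e^{-m\Phi(s)}\Omega,
\end{equation}
where the first integral is taken at time $s$ and $c_n$ is a dimensional constant.

Suppose $\|\sigma\|<\infty$. Since the solution is regular, \eqref{e-Theta} and local elliptic estimates show that $H$ and $G$ are bounded on compact time intervals. This justifies the uses of the heat kernel below.

We say that the flow is {\it normalized} after replacing $\omega$ by $m\omega$ and $t$ by $m(t-t_0)$. Then $t_0$ and $s$ become $0$ and $-1$. We have $R\ge-n$ on $[-1,0]$, $\Theta=\omega-|t|\Ric$, and $\|\sigma\|^2=\int H(\cdot,-1)\,dV_{-1}$.

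\begin{lma}\label{l-section}
In the normalized flow, let $u=u_{-1}$ and $\nu_t=\nu_{y,0;t}$. There is $C=C(n)$ such that:
\begin{enumerate}
\item[(i)] $H(y,0)+G^2(y,0)\le Ce^{u(y,0)}\|\sigma\|^2$;
\item[(ii)] for all $Y\ge0$ and $t\in[-\frac14,0)$,
$$H(y,0)\ge\int_{\{u(\cdot,t)\le Y\}}H\,d\nu_t-Ce^Y|t|\,\|\sigma\|^2 .$$
\end{enumerate}
\end{lma}

\begin{proof}
Away from the zeros of $\sigma$, the function $w=\log H$ satisfies $\Box w=0$ and $\ddb w=-\Theta$. The Bochner formula gives $\Box|\p w|^2=-|\nabla\nabla w|^2-|\Theta|^2$, where $\nabla\nabla$ denotes the $(2,0)$ Hessian. Since $G^2=e^w|\p w|^2$, we obtain
\begin{equation}\label{e-Bochner}
\Box H=-G^2,\qquad \Box G^2\le-Z+2|\Theta|G^2,\qquad Z:=|\nabla\nabla\sigma|^2+|\Theta|^2H.
\end{equation}
These hold everywhere by continuity. By Lemma \ref{l-Bamler}(ii), $H\le C_1e^u\|\sigma\|^2$ for $t\in[-\frac12,0]$. Scale $\sigma$ so that $C_1e^{Y+2}\|\sigma\|^2=1$. Then $H\le1$ on the set $\{u\le Y+2,\ t\ge-\frac12\}$.

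On this set $|\p H|\le G$ and $|\p G^2|\le G\sqrt{2Z}$. So $Q=(5+H)G^2$ satisfies
$$\Box Q\le-5Z+12|\Theta|G^2-G^4+2G^2\sqrt{2Z}\le-Z-\tfrac14G^4+144|\Theta|^2$$
and $|\p Q|\le6G\sqrt{2Z}+G^3$. Let $\zeta$ be the product of a cutoff in $u$ and a cutoff in $t$, supported in the above set and equal to $1$ on $\{u\le Y+1,\ t\ge-\frac14\}$. By Lemma \ref{l-Bamler}(i), we may assume $|\nabla\zeta|+|\Box\zeta|\le C$. Young's inequality gives
$$\Box(\zeta^4Q)\le\zeta^4\Box Q+C\zeta^2G^2+C\zeta^3(G\sqrt Z+G^3)\le C(1+|\Theta|^2).$$

Let $I(t)=\int R\,d\nu_t$. Then $I'=\int|\Ric|^2d\nu_t$, and $-n\le I\le n/|t|$ by Lemma \ref{l-Bamler}(iii). Integrating by parts in $t$, we get
$$\int_{-1/2}^0\int|\Theta|^2d\nu_t\,dt\le n+2\int_{-1/2}^0t^2I'(t)\,dt\le C .$$
Therefore $\int\zeta^4Q\,d\nu_t\le C$, and so
\begin{equation}\label{e-G}
\int_{\{u\le Y+1\}}G^2\,d\nu_t\le C,\qquad -\tfrac14\le t\le0 .
\end{equation}
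Taking $t=0$ and $Y=u(y,0)$ proves (i).

For (ii), let $\xi$ be a cutoff in $u$ which is $1$ for $u\le Y$ and $0$ for $u\ge Y+1$. On its support, $\Box(\xi H)\ge-C(1+G^2)$. Integrate against $\nu_r$ for $r\in[t,0]$ and use \eqref{e-G}.
\end{proof}

\begin{proof}[Proof of convergence in Theorem \ref{t-limit}]
Fix $[a,b]\subset(0,T)$ and a coordinate ball $B_4\Subset M$, with coordinates $z^\alpha$ and Euclidean metric $\omega_E$. Constants will be independent of large $j$ and of $t_0\in[a,b]$. We will show that
\begin{equation}\label{e-equiv}
C^{-1}\omega_E\le\omega_j(t_0)\le C\omega_E\quad\text{on }B_1 .
\end{equation}

By (i) and (ii), the $\Phi_j$ are locally uniformly bounded. Since $\p_t^2\Phi_j=-R\le n/t$, so are the $\p_t\Phi_j$. Thus on $B_4$, at time $t_0$, we have $\omega_j=\ddb P$ with
\begin{equation}\label{e-P}
|P|\le C,\qquad C^{-1}\le\omega_j^n/\omega_E^n\le C .
\end{equation}

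{\bf Step 1.} Take $T'\in(b,T)$. Since $ms=l-1$, the metric $|\cdot|_\Omega^2e^{-m\psi_j(s)}$ on $K_M^{l-1}$ has curvature $m(-s\Ric(\Omega)+\ddb\psi_j(s))$. This is positive on $M$, and is as large as we wish on $B_4$ once $l$ is large. Fix such an $l$.

Let $x\in B_3$. Apply H\"ormander's theorem for $K_M^{l-1}$-valued $(n,0)$-forms on the Stein manifold $M$ \cite{De}, with a cutoff of $(n+2)\log|z-x|^2$ added to the weight. We obtain a holomorphic section $\sigma$ of $K_M^l$ which has the same $1$-jet at $x$ as $(z^\alpha-x^\alpha)(dz^1\wedge\dots\wedge dz^n)^l$, and satisfies $\int_M|\sigma|_\Omega^2e^{-m\psi_j(s)}\Omega\le C$. As $\Phi_j\ge\psi_j$, we have $\|\sigma\|\le C$ for the flow $\omega_j$.

Write $u=u_s(\cdot,t_0)$ for this flow. Lemma \ref{l-section}(i) gives $|dz^\alpha|^2_{\omega_j}\le Ce^u$ at $x$. With \eqref{e-P}, we get
\begin{equation}\label{e-rough}
C^{-1}e^{-u}\omega_E\le\omega_j\le Ce^{(n-1)u}\omega_E\quad\text{on }B_3 .
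\end{equation}
It remains to bound $u$ on $B_1$. By Lemma \ref{l-Bamler}(i), its Euclidean gradient $Du$ satisfies
\begin{equation}\label{e-Du}
|Du|^2\le C\Delta_EP,\qquad |Du|\le Ce^{nu}\quad\text{on }B_3 .
\end{equation}

{\bf Step 2.} We bound the average of $u$. By \eqref{e-P}, $\int_{B_3}\Delta_EP\le C$. Estimating the distance $d$ of $\omega_j(t_0)$ along Euclidean segments, we find
$$\int_{B_2}\int_{B_2}d(x,y)\,dx\,dy\le C\int_{B_2}(\Delta_EP)^{1/2}\le C .$$
So for at least half of the points $x\in B_2$, in Lebesgue measure, a geodesic ball of bounded radius about $x$ contains half of $B_2$. Such a ball has volume at least $C^{-1}$ by \eqref{e-P}, so $u(x)\le C$ by Lemma \ref{l-Bamler}(ii). The Poincar\'e inequality and \eqref{e-Du} now give $\int_{B_2}u\le C$.

{\bf Step 3.} Let $x\in B_1$. Let $\bar u_k$ be the average of $u$ on the Euclidean ball $B(x,2^{-k})$, and put
$$\theta_k=2^{k(2n-2)}\int_{B(x,2^{-k})}\Delta_EP .$$
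Jensen's formula and $|P|\le C$ give $\sum_{k\ge0}\theta_k\le C$. By the Poincar\'e inequality, $|\bar u_{k+1}-\bar u_k|\le C\theta_k^{1/2}$. Since $u\ge0$, Step 2 gives $\bar u_0\le C$. Hence $\bar u_k\le C+C\sqrt k$.

On the other hand, $e^{-nu}$ is uniformly Lipschitz by \eqref{e-Du}. So $u\ge u(x)-1$ on $B(x,2^{-k})$ for some $k\le C(1+u(x))$. Thus $u(x)\le C+C\sqrt{1+u(x)}$, and so $u(x)\le C$.

This proves \eqref{e-equiv}. The interior derivative estimates of \cite{SW} then give uniform local bounds on all derivatives of $\omega_j$, and hence of $\Phi_j$.
\end{proof}

\section{completeness of the limit}

In this section we prove the second part of Theorem \ref{t-limit}. We need the following consequence of Bamler's compactness and structure theorems \cite{Ba2,Ba3}; see in particular \cite[Theorems 2.4, 2.5 and 2.18]{Ba3}.

\begin{thm}\label{t-soliton}
Let $(N_i,g_i(t))$, $t\in[-T_i,0]$, be complete Ricci flows with bounded curvature and real dimension $2n$, with $T_i\to\infty$. Suppose $y_i\in N_i$ and $u_{-\tau}(y_i,0)\to-W<\infty$ for every $\tau>0$, where $W$ is independent of $\tau$. After passing to a subsequence, there are a connected, possibly incomplete, manifold $(X,g_X)$ and a smooth function $f$ on $X$ with the following properties. Give $\cR=X\times(-\infty,0)$ the metrics $g(t)=|t|g_X$ and the time vector field $\p_{\mathfrak t}=\p/\p t+\nabla^{g(t)}f$.
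\begin{enumerate}
\item[(a)] $\Ric+\nabla^2f=g/(2|t|)$ and $f-|t|(|\nabla f|^2+R)=W$. On each time slice, $(4\pi|t|)^{-n}e^{-f}dV$ is a probability measure.
\item[(b)] For large $i$, any compact subset of $\cR$ embeds in $N_i\times[-T_i,0)$ by maps which preserve time and carry $\p_{\mathfrak t}$ to $\p_t$. Under these maps, $g_i\to g$ and $K(y_i,0;\cdot,\cdot)\to(4\pi|t|)^{-n}e^{-f}$ smoothly.
\item[(c)] There are $\chi_a\in C_c^\infty(X,[0,1])$, equal to $1$ on any given compact set for large $a$, with $\int_X|\nabla\chi_a|^2e^{-f}dV\to0$.
\end{enumerate}
\end{thm}

Here $X$ is the regular part of a metric soliton. Property (c) holds because the singular set has Minkowski codimension four, $f$ is bounded below, and $e^{-f}$ is integrable.

From now on we work along the convergent subsequence of Theorem \ref{t-limit}, and fix $t_0\in(0,T)$. For the flow $\omega_j$, put $\hat u_j=u_{t_0/2}(\cdot,t_0)$. Let $\hat D_j$ be the function $D_r$ of Lemma \ref{l-Bamler}(v), with $t=t_0$ and $r=3t_0/4$. We write $H_j[\sigma]$ and $\|\sigma\|_j$ for the quantities in \eqref{e-norm}.

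\begin{lma}\label{l-peak}
Suppose $x_j,y_j\in U_j$ satisfy $\hat u_j(x_j),\hat u_j(y_j)\le Y$ and $\hat D_j(x_j,y_j)=1$, for some $Y>0$. Then there is $l\ge4$ such that, for infinitely many $j$, there is a holomorphic section $\sigma_j$ of $K^l_{U_j}$ with
$$\|\sigma_j\|_j^2\le2(4\pi e)^n,\qquad H_j[\sigma_j](y_j,t_0)\ge\tfrac14,\qquad H_j[\sigma_j](x_j,t_0)\le\tfrac1{100}.$$
\end{lma}

\begin{proof}
Suppose not. Then for each $l$ there is $j(l)$ such that no such section exists for $j\ge j(l)$.

{\bf Step 1: a soliton limit.} Along a subsequence, the monotone functions $\tau\mapsto u_{t_0-\tau}(y_j,t_0)$ converge pointwise on $(0,t_0/2]$. The limit function tends to some $-W\in[0,Y]$ as $\tau\to0$. Choose $j_i\ge\max_{l\le i^2}j(l)$ in this subsequence, so large that the values at $\tau=i^{-2}$ and $\tau=i^{-1/2}$ are within $1/i$ of their limits.

Normalize the flow $\omega_{j_i}$ using $l=i$. By monotonicity, Theorem \ref{t-soliton} applies at the points $y_{j_i}$. The complex structures are parallel and independent of time, so they subconverge to a parallel, $\p_{\mathfrak t}$-invariant complex structure $J$ on the slices of $\cR$. By (a), $\nabla^2f$ is $J$-invariant, so $\nabla f$ is holomorphic. Also by (a), the function $v=|t|(f-n-W)$ satisfies
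\begin{equation}\label{e-v}
\ddb v=\omega-|t|\Ric(\omega),\qquad \p_{\mathfrak t}v=\Delta v .
\end{equation}

{\bf Step 2: the limit of the line bundles.} Let $E_i$ be the bundle $K^l$ with the metric \eqref{e-h}. Consider a box in $\cR$, formed by moving a small coordinate ball along $\p_{\mathfrak t}$ for a short time. On it choose holomorphic frames of $E_i$ which are independent of time, and let $e^{-w_i}$ be their squared norms. By \eqref{e-Theta} and \eqref{e-v}, $\ddb(w_i-v)$ and $\p_{\mathfrak t}(w_i-v)$ tend to zero smoothly. By the local $\p\bar\p$-lemma, we can shrink the box and multiply the frames by nonvanishing holomorphic functions so that $w_i\to v$ smoothly.

Cover $\cR$ by countably many such boxes. The transition functions are holomorphic and independent of time, and their moduli tend to $1$. So they subconverge to locally constant functions with values in $U(1)$. These define a flat unitary line bundle $F$ on $\cR$. Patching by a partition of unity gives isomorphisms $F\to E_i$ over compact sets. Under them, the metric of $E_i$ converges smoothly to $e^{-v}|\cdot|_F^2$, and the operators $\bar\p$ and $\p_t$ converge to those of $F$.

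We now remove the holonomy of $F$, as in \cite{DS}. Fix $k\ge1$ and use $l=ki$ in place of $l=i$. This replaces $E_i$, with its metric, by $E_i^k$, and rescales the normalized flow by the factor $k$. The map $(x,t)\mapsto(x,t/k)$ identifies $\cR$ with its rescaling. It preserves $f$ and $J$, pulls $kv$ back to $v$, and is isotopic to the identity. So the new flows converge to the same $\cR$, with $F^k$ in place of $F$.

The holonomy of $F$ lies in the compact metrizable group $\mathrm{Hom}(\pi_1(X),U(1))$. Hence there are integers $k_a\ge1$ such that the holonomy of $F^{k_a}$ tends to the trivial character. Then $F^{k_a}$ converges to the trivial flat bundle on compact sets. Take a diagonal sequence $l=k_ai_a$, $j=j_{i_a}$, with $i_a\ge k_a$ and $i_a\to\infty$, and index it again by $i$. It satisfies $l\to\infty$ and $j\ge j(l)$, and Theorem \ref{t-soliton}(b) still holds. Moreover, over an exhaustion of $\cR$ there are smooth sections $e_i$ of $E_i$ with
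\begin{equation}\label{e-frame}
|e_i|^2\to e^{-v},\qquad \bar\p e_i/e_i\to0,\qquad \p_te_i/e_i\to0
\end{equation}
smoothly on compact sets. Denote the two marked points by $x$ and $y$. In the normalized flows, $u=u_{-1}$ is at most $Y$ at $(x,0)$ and at $(y,0)$, by Lemma \ref{l-Bamler}(i).

{\bf Step 3: holomorphic sections.} At time $-1$, the sections of $E_i$ are $(n,0)$-forms with values in $K^{l-1}$. The latter bundle carries the metric $|\cdot|_\Omega^2e^{-m\Phi_j(s)}$, whose curvature is the complete normalized metric $\omega(-1)$. By H\"ormander's theorem \cite{De}, there is a holomorphic section within $L^2$ distance $C\|\bar\p(\chi_ae_i)\|$ of $\chi_ae_i$.

Let $a\to\infty$ slowly with $i$. By Theorem \ref{t-soliton}(c) and \eqref{e-frame}, we obtain holomorphic sections $\sigma_i$ such that $\sigma_i/e_i\to1$ in $L^2_{loc}(X\times\{-1\})$ and
\begin{equation}\label{e-mass}
\|\sigma_i\|^2\to\int_{X\times\{-1\}}e^{-v}dV=(4\pi)^ne^{n+W}\le(4\pi e)^n .
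\end{equation}
Write $H=|\sigma_i|^2$ and $\nu_t=\nu_{y,0;t}$. For $t\in[-1,0)$, \eqref{e-Bochner} and Lemma \ref{l-Bamler}(ii) give
$$\int H\,d\nu_t\le\int H\,d\nu_{-1}\le Ce^Y.$$
The densities of $\nu_t$ have a positive limit on $\cR$, so $\sigma_i/e_i$ is locally bounded in $L^2$ on these slices. By \eqref{e-frame} and elliptic estimates, it subconverges locally uniformly on $X\times[-1,0)$. The limit $q$ is holomorphic on each slice, with $\p_{\mathfrak t}q=0$, and $q=1$ at $t=-1$. Since $X$ is connected, the identity theorem shows that the set of times at which $q\equiv1$ is open as well as closed. Therefore
\begin{equation}\label{e-H}
H\to e^{-v}\quad\text{locally uniformly on }X\times[-1,0).
\end{equation}

{\bf Step 4: the value at $y$.} Since $u\ge0$ and $\Box u\ge0$, we have $\int u\,d\nu_t\le Y$. Hence $\nu_t(\{u\le4Y\})\ge\frac34$. Choose a compact set $X'\subset X$ of measure greater than $\frac34$ for the probability measure in Theorem \ref{t-soliton}(a).

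Fix $t<0$ so close to $0$ that $v\le\frac14$ on $X'\times\{t\}$, and that the error term in Lemma \ref{l-section}(ii), with $4Y$ in place of $Y$, is at most $\frac1{10}$. By \eqref{e-H},
$$\liminf_{i\to\infty}H(y,0)\ge\tfrac12e^{-1/4}-\tfrac1{10}>\tfrac14 .$$

{\bf Step 5: the value at $x$.} Let $\e>0$. By \eqref{e-mass} and \eqref{e-H}, there is a compact connected set $X''\subset X\times\{-1\}$ with nonempty interior such that, for large $i$, the integral of $H(\cdot,-1)$ outside the image $X_i''$ of $X''$ is at most $\e$. By \eqref{e-Bochner} and Lemma \ref{l-Bamler}(ii),
$$H(x,0)\le\int H\,d\nu_{x,0;-1}\le Ce^Y\e+\nu_{x,0;-1}(X_i'')\sup_{X_i''}H .$$
The supremum stays bounded. The sets $X_i''$ have bounded diameter and $\nu_{-1}$-measure bounded below. By Lemma \ref{l-Bamler}(iv), they are at bounded distance from a center of $\nu_{-1}$.

By Lemma \ref{l-Bamler}(v), the Wasserstein distance between $\nu_{x,0;-1}$ and $\nu_{-1}$ is at least $\sqrt m\,\hat D_j(x,y)=\sqrt m$, which tends to infinity. So the distance between their centers tends to infinity, and $\nu_{x,0;-1}(X_i'')\to0$ by Lemma \ref{l-Bamler}(iv). As $\e$ is arbitrary, $H(x,0)\to0$.

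For large $i$, the section $\sigma_i$ has all the required properties. This contradicts $j\ge j(l)$.
\end{proof}

The next lemma allows us to replace the sections $\sigma_j$ by a single section on $M$.

\begin{lma}\label{l-small}
Fix $l\ge4$. Let $\sigma_j$ be holomorphic sections of $K^l_{U_j}$ with $\|\sigma_j\|_j$ bounded and $\sigma_j\to0$ uniformly near $p$. If $\hat D_j(p,y_j)$ is bounded, then $H_j[\sigma_j](y_j,t_0)\to0$.
\end{lma}

\begin{proof}
Put $s_1=t_0/2$ and $r=3t_0/4$, and let $B$ be a small closed coordinate ball about $p$. Constants may depend on $l$ and $t_0$, but not on $j$. The flows converge smoothly near $B\times[s_1,t_0]$. By Lemma \ref{l-Bamler}(ii) and (v), $\hat u_j(p)\le C$ and $\hat u_j(y_j)\le C$.

The function $a(z,t)=\nu_{z,t;s_1}(B)$ solves the heat equation. Comparing with the Dirichlet problem on $B$, we get $a(p,t_0)\ge c>0$. By Lemma \ref{l-Bamler}(iv), $a(\cdot,r)\ge c/2$ at some point within bounded distance of a center of $\nu_{p,t_0;r}$. This center is at bounded distance from a center of $\nu_{y_j,t_0;r}$. By Lemma \ref{l-Bamler}(vi), $a(\cdot,r)$ has a uniform positive lower bound on a ball which carries half of $\nu_{y_j,t_0;r}$. Hence $\nu:=\nu_{y_j,t_0;s_1}$ satisfies $\nu(B)\ge c'>0$.

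Write $H=H_j[\sigma_j]$. For $s_1\le t\le s$, \eqref{e-R} and \eqref{e-Theta} give
$$\p_t(H\,dV)=\big(-mn+(m(t_0-t)-1)R\big)H\,dV\ge-CH\,dV .$$
Thus $\int H\,dV\le C$ at time $s_1$, and $\int H\,d\nu\le C$ by Lemma \ref{l-Bamler}(ii). By \eqref{e-Bochner} and $|\p H|^2\le HG^2$, we have $\Box\log(H+\delta)\le0$ for every $\delta>0$. Letting $\delta\to0$, we obtain for large $j$
$$\log H(y_j,t_0)\le\int\log H\,d\nu\le C+c'\log\sup_BH(\cdot,s_1).$$
The right side tends to $-\infty$.
\end{proof}

\begin{proof}[Proof of completeness in Theorem \ref{t-limit}]
Suppose $\omega(t_0)$ is incomplete. Then there is a curve $\gamma:[0,1)\to M$ of finite length $L$, with $\gamma(0)=p$, which leaves every compact set. Choose $a_j\to1$ so slowly that $\gamma([0,a_j])\subset U_j$, that $\omega_j(t_0)\le4\omega(t_0)$ along $\gamma([0,a_j])$, and that $x_j=\gamma(a_j)$ satisfies
\begin{equation}\label{e-x}
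\Phi_j(x_j,t_0)-\Phi(x_j,t_0)\to0 .
\end{equation}
Then $\hat D_j(p,\cdot)\le2L$ on $\gamma([0,a_j])$.

The function $\hat D_j(x_j,\cdot)$ is continuous on $U_j$. It tends to infinity at $\p U_j$, because the flow $\omega_j$ is complete with bounded curvature. Since $\gamma$ leaves $U_j$, there is $y_j=\gamma(a_j')\in U_j$ with $a_j'>a_j$ and $\hat D_j(x_j,y_j)=1$. As $\hat u_j(p)$ is bounded, Lemma \ref{l-Bamler}(v) shows that $\hat u_j$ is uniformly bounded at $y_j$ and on $\gamma([0,a_j])$.

Let $l$ and $\sigma_j$ be given by Lemma \ref{l-peak}. By \eqref{e-norm}, a subsequence of $\sigma_j$ converges locally uniformly to a holomorphic section $\sigma$ of $K_M^l$. By Fatou's lemma, $\int_M|\sigma|^2_\Omega e^{-m\Phi(s)}\Omega<\infty$. Since $\Phi_j\ge\Phi$, the norms $\|\sigma\|_j$ are bounded. Applying Lemma \ref{l-small} to $\sigma-\sigma_j$ at $x_j$ and at $y_j$, we get
$$\liminf_{j\to\infty}H_j[\sigma](y_j,t_0)\ge\tfrac14,\qquad
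\limsup_{j\to\infty}H_j[\sigma](x_j,t_0)\le\tfrac1{100}.$$

Now consider the fixed function $H_\infty=|\sigma|_\Omega^2e^{-m\Phi(t_0)}$ on $M$. Using $\Phi_j\ge\Phi$ at $y_j$ and \eqref{e-x} at $x_j$, we obtain
\begin{equation}\label{e-osc}
\liminf_{j\to\infty}H_\infty(y_j)\ge\tfrac14,\qquad
\limsup_{j\to\infty}H_\infty(x_j)\le\tfrac1{100}.
\end{equation}
On the other hand, Lemma \ref{l-section}(i) bounds the gradient of $H_j[\sigma](\cdot,t_0)$ along $\gamma([0,a_j])$, uniformly in $j$. Letting $j\to\infty$, we see that $|\nabla H_\infty|_{\omega(t_0)}\le C$ along all of $\gamma$. Since $\gamma$ has finite length, $H_\infty(\gamma(a))$ has a limit as $a\to1$. This contradicts \eqref{e-osc}, because $a_j\to1$ and $a_j'\to1$. Hence $\omega(t_0)$ is complete.
\end{proof}

\end{document}
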